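# The nonlinear Lax–Mizohata theorem: non-existence for Gevrey data, and a non-hyperbolic system solvable for all smooth data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We strengthen the non-existence theorem of Métivier and Ndoumajoud–Texier for non-hyperbolic first-order systems. We allow real eigenvalues of variable multiplicity, rule out a larger class of solutions, and obtain non-existence for generic Gevrey data. If the non-real eigenvalues are semisimple of constant multiplicity, every Gevrey index greater than 1 is allowed, which is optimal. We also show that some hypothesis on the real eigenvalues is necessary. In every dimension $d\ge2$ there is a non-hyperbolic semilinear system, with constant coefficients and cubic nonlinearity, that has a local $C^\infty$ solution for every $C^\infty$ datum.

## 1. Introduction

Consider the Cauchy problem
$$\partial_tu+F(t,x,u,\nabla_xu)=0,\qquad u|_{t=0}=g,\tag{1.1}$$
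where $t\ge0$, $x\in\mathbb R^d$, $u\in\mathbb R^N$, and $F$ is smooth. Write $z=(t,x,u,p)$ for the argument of $F$ and fix $z^0=(0,x^0,u^0,p^0)$. The principal symbol is $A(z,\xi)=\sum_j\xi_j\partial_{p_j}F(z)$. We denote by $G^\gamma$ the Gevrey class defined by $|\partial^\alpha g|\le C^{|\alpha|+1}|\alpha|!^\gamma$.

### Known results

Two hypotheses appear in the literature.

**(NH)** For some $\xi^0\in\mathbb S^{d-1}$, the matrix $A(z^0,\xi^0)$ has a non-real eigenvalue.

**(CM)** For $z$ near $z^0$ and $\xi\in\mathbb S^{d-1}$, the real eigenvalues of $A(z,\xi)$ are semisimple and of constant multiplicity.

In [NT2], (CM) is worded at $z^0$ and is used on a neighbourhood of $z^0$; see Section 3.6 there.

Under (NH) alone, if $1+d/2<s\le\sigma<2s-1-d/2$, some $H^\sigma$ datum has no local $C^0_tH^s_x$ solution [M05, NT1]. The strongest general non-existence theorem I know of removes the upper bound on $\sigma$.

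> **Theorem** (Métivier [M05, Section 4]; Ndoumajoud–Texier [NT2, Theorem 1]). Assume (NH) and (CM). For every $s>2+d/2$ and every finite $\sigma$, some $g\in H^\sigma$ has no local $C^0_tH^s_x$ solution near $(0,x^0)$.

The authors of [NT2] single out its extension to Gevrey spaces as an important future development.

Without (CM), failure of Hölder continuity of the flow is known for quasilinear systems in Sobolev spaces [M05, LNT]. For analytic quasilinear systems, Morisse [Mo] proved this in $G^\gamma$ for $\gamma>m_0+1$, where $m_0$ is the multiplicity of the most unstable eigenvalue. He reaches $\gamma>2$ or $\gamma>3/2$ under further spectral assumptions. These are instability theorems and do not assert non-existence. Analyticity conditions on the data are known to be necessary for special analytic equations, such as elliptic systems and scalar complex equations [M05, LMX].

### New results

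We replace (CM) by the following condition.

**(S)** For each $\xi^1\in\mathbb S^{d-1}$ there is a smooth invertible complex matrix $Q(z,\xi)$, defined near $(z^0,\xi^1)$, such that $QAQ^{-1}=\operatorname{diag}(H,E)$, where $H$ is Hermitian and $E$ has no real eigenvalue. A block may be absent.

Condition (CM) implies (S), with $H$ diagonal. Condition (S) is strictly weaker. For example, it holds for an elliptic system coupled through lower-order terms to an arbitrary symmetric hyperbolic system.

Let $m\ge1$ be an integer with the following property. For every $\xi\in\mathbb S^{d-1}$, each non-real eigenvalue of $A(z^0,\xi)$ either has algebraic multiplicity at most $m$, or is semisimple of constant multiplicity near $(z^0,\xi)$. One can always take $m=\lfloor N/2\rfloor$.

Call $g$ **solvable** if (1.1) has a solution on some $[0,T]\times B(x^0,r)$ with $u$ and $\nabla_xu$ Lipschitz. If $F$ is affine in $p$ (the quasilinear case), we require only that $u$ be Lipschitz and solve the equation almost everywhere. By Sobolev embedding and the equation, this includes all $C^0_tH^s_x$ solutions with $s>2+d/2$, and with $s>1+d/2$ in the quasilinear case.

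**Theorem A.** *Assume (NH) and (S). There is an explicit compactly supported $h\in\bigcap_{\gamma>m}G^\gamma$, flat at $x^0$ and depending only on $d,N,m,x^0,\xi^0$, with the following properties.*

1. *For every $g\in C^1$ with $g(x^0)=u^0$ and $\nabla g(x^0)=p^0$, the datum $g+\alpha h$ is solvable for at most one $\alpha\in\mathbb R$. In particular, some compactly supported datum in $\bigcap_{\gamma>m}G^\gamma$ is not solvable.*
2. *Let $X$ be a Fréchet space that contains $h$ and embeds continuously in $C^1_{\rm loc}$. Among the $g\in X$ with $(g(x^0),\nabla g(x^0))$ close to $(u^0,p^0)$, the solvable data form a meagre set.*

Part 2 applies to $H^\sigma$ for $\sigma>1+d/2$, to $C^\infty$, and to the Gevrey Banach spaces of index $\gamma>m$. Thus Theorem A improves the theorem above in its hypothesis, its class of solutions and its class of data. For $m=1$ the range $\gamma>1$ is optimal, by the Cauchy–Kovalevskaya theorem.

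One might expect (NH) alone to suffice, as it does for linear systems. It does not.

**Theorem B.** *Let $d\ge2$. For all smooth complex-valued $g_0(x)$, $g_1(x)$, $f(t,x)$ there are $T>0$ and $u\in C^\infty([0,T]\times[-1,1]^d;\mathbb C)$ such that*
$$\partial_t^2u-\partial_1\partial_2u=u^3+f,\qquad u|_{t=0}=g_0,\quad\partial_tu|_{t=0}=g_1.\tag{1.2}$$
*If $g_0=g_1=0$ and $f=0$, then $u$ can be chosen flat at $t=0$ and not identically zero in any neighbourhood of the origin.*

**Corollary C.** *For $d\ge2$, consider the real $6\times6$ system*
$$\partial_tu=v,\qquad\partial_tv=\partial_2w+u^3,\qquad\partial_tw=\partial_1v,\qquad(u,v,w)\in\mathbb C^3.$$
*It satisfies (NH) at every point, yet it has a local $C^\infty$ solution for every $C^\infty$ datum. Hence Theorem 1 of [NT2] becomes false if (CM) is deleted, for every $s$.*

*Proof.* The eigenvalues of the symbol are $0$ and $\pm\sqrt{\xi_1\xi_2}$. Given data $(u_0,v_0,w_0)$, put $r=w_0-\partial_1u_0$. Solve (1.2) with data $(u_0,v_0)$ and $f=\partial_2r$, and set $v=\partial_tu$, $w=\partial_1u+r$. The last assertion concerns data of high finite regularity; it follows in the same way from Section 4.3. ∎

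In this example (CM) fails only in the directions $\xi_1\xi_2=0$. So it is not even enough to assume (CM) near the unstable direction $\xi^0$.

For $d=2$, equation (1.2) is a cubic wave equation with data on a timelike plane. The last statement of Theorem B is therefore a failure of Holmgren's uniqueness theorem for an analytic semilinear wave equation with zero data. Métivier's counterexamples to nonlinear Holmgren uniqueness [M93] concern other operators (see the survey [LL]). Those of Alinhac–Baouendi [AB] are linear, with a non-analytic potential.

The proof of Theorem A uses the classical Carleman method of Calderón, Hörmander and Trèves: convex weights and freezing of coefficients. The proof of Theorem B is a Nash iteration [Na]. As in Källén [Kä], the error is reduced many times before the frequency is raised. Convex integration has been applied to semilinear wave equations in [QZ], for solutions below $C^1$.

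We do not treat the transition problem of [NT2, Theorem 2]. We also leave open whether (S) can be dropped when $d=1$.

## 2. A Carleman estimate

In Sections 2 and 3 we take $x^0=0$ and assume (S). Let $z(t,x)$ be a Lipschitz map on $\mathbb R^{1+d}$ with $z(0,0)=z^0$, taking values in a sufficiently small neighbourhood of $z^0$. Set
$$A_j(t,x)=\partial_{p_j}F(z(t,x)),\qquad L=\partial_t+\sum_jA_j\partial_j .$$
Let $\|\cdot\|$ be the norm of $L^2(\mathbb R^{1+d})$. For $\mu\ge1$, put $\|v\|_{1,\mu}=\|v\|+\mu^{-1}\|\nabla_{t,x}v\|$, and let $\|\cdot\|_{-1,\mu}$ be the dual norm. Fix a real cutoff $\chi\in\bigcap_{\gamma>1}G^\gamma(\mathbb R^d)$ with $0\le\chi\le1$, equal to 1 on $B(0,1)$ and supported in $B(0,2)$.

We use Bony's paradifferential calculus in $x$, with $t$ as a parameter [M08, Chapters 5–6]. We need the following facts.

- If $a$ is a symbol of order $r$, bounded in $x$, then $T_a$ has order $r$ on the Sobolev scale.
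- If $a,b$ have orders $r,r'$ and are Lipschitz in $x$, then $T_aT_b-T_{ab}$ has order $r+r'-1$, and $T_a^*-T_{a^*}$ has order $r-1$.
- The operator $\sum_jA_j\partial_j-T_{iA}$ is bounded on $L^2$.

We also use Friedrichs' lemma: $[\chi(D_x/R),L]$ is bounded on $L^2$, uniformly in $R\ge1$.

**Lemma 2.1.** *For large $\mu$ and all $v\in H^1(\mathbb R^{1+d})$,*
$$\|v\|\le C\mu^{-1}\|(L+\mu)v\|+C\|v\|_{-1,\mu}.$$

*Proof.* Near each $(z^0,\xi^1)$ there is a constant Hermitian matrix $G$ with $\operatorname{Re}(iGE)>0$, where $\operatorname{Re}$ denotes the Hermitian part. To see this, put $iE(z^0,\xi^1)$ in Jordan form with small off-diagonal entries. In that basis take $G$ diagonal, with entries the signs of the real parts of the eigenvalues.

Cover the sphere by finitely many such neighbourhoods, with matrices $Q_k,H_k,E_k,G_k$ and a subordinate partition of unity $\psi_k$. Let $X_k,Y_k$ be the two groups of rows of $\psi_kQ_k$. Then $X_kA=H_kX_k$ and $Y_kA=E_kY_k$ on the sphere. Put
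$$Z_k=(\operatorname{Re}iG_kE_k)^{1/2}Y_k,\qquad S_H=\sum X_k^*X_k,\qquad S_E=\sum Y_k^*G_kY_k .$$
Extend these symbols homogeneously of degree 0, and cut them off near $\xi=0$. For $|\xi|\ge1$,
$$\operatorname{Re}(iS_HA)=0,\qquad\operatorname{Re}(iS_EA)=|\xi|\sum Z_k^*Z_k,\qquad\sum(X_k^*X_k+Z_k^*Z_k)\ge c>0.\tag{2.1}$$

Let $f=(L+\mu)v$, and let $S$ be $S_H$ or $S_E$. Pair $f$ with $(\operatorname{Re}T_S)v$ and integrate by parts in $t$. Since $T_{\partial_tS}$ is bounded, the calculus gives
$$\big|\mu\operatorname{Re}(T_Sv,v)+\operatorname{Re}(T_{\operatorname{Re}(iSA)}v,v)\big|\le C(\|f\|\|v\|+\|v\|^2).\tag{2.2}$$

Suppose first that the spatial spectrum of $v$ lies in $|\xi|\ge K\mu$, with $K\ge1$. Applying (2.2) to $S_H$ and to $S_E$ gives
$$\mu\sum\|T_{X_k}v\|^2\le C(\|f\|\|v\|+\|v\|^2),\qquad\sum\|T_{Z_k}v\|_{L^2H^{1/2}}^2\le C(\|f\|\|v\|+\mu\|v\|^2).$$
Also $\|T_{Z_k}v\|^2_{L^2H^{-1/2}}\le C(K\mu)^{-1}\|v\|^2$. By interpolation,
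$$\sum\|T_{Z_k}v\|^2\le CK^{-1/2}(\mu^{-1}\|f\|\|v\|+\|v\|^2).$$
By (2.1), the column $(X_k,Z_k)_k$ has a left inverse of order 0. Hence
$$\|v\|^2\le C\sum(\|T_{X_k}v\|^2+\|T_{Z_k}v\|^2)+C\mu^{-2}\|v\|^2 .$$
Fix $K$ large. For large $\mu$ these inequalities give $\mu\|v\|\le C\|f\|$.

For general $v$, let $J=\chi(D_x/K\mu)$ and apply this to $(1-J)v$. With Friedrichs' lemma we get
$$\|v\|\le C\mu^{-1}\|f\|+C\|Jv\|.$$
The equation expresses $\partial_tJv$ through $Jf$, $\mu Jv$, $\nabla_xJv$ and $[L,J]v$. So $\|Jv\|_{1,\mu}\le C(\|v\|+\mu^{-1}\|f\|)$, and
$$\|Jv\|^2=(v,J^2v)\le C\|v\|_{-1,\mu}(\|v\|+\mu^{-1}\|f\|).$$
Young's inequality finishes the proof. ∎

For $a\in\mathbb R^d$ and $1\le\tau\le\mu$, define
$$\ell=\frac\tau\mu,\qquad s=t+|x-a|^2,\qquad\phi=-\mu s+\frac{\mu s^2}{2\ell},\qquad\kappa=\mu\tau^{-m/2}.$$

**Proposition 2.2.** *There are $\eta\in(0,1/4)$ and $C$ with the following property. If $|a|\le\eta$ and $\kappa\ge C\mu^{1/2}$, then*
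$$\kappa\|e^\phi v\|\le C\|e^\phi Lv\|$$
*for all $v\in H^1$ supported in $\Gamma=\{|s|\le\eta\ell,\ |x-a|\le\eta\}$.*

*Proof.* Since $\kappa\le\mu$, the hypothesis forces $\mu$ to be large. Put $L_\phi=e^\phi Le^{-\phi}$. We must show that $\kappa\|v\|\le C\|L_\phi v\|$.

*Step 1: reduction to frequencies $O(\mu)$.* We have $L_\phi=L-\phi'(s)G$, where now $G=I+2\sum_j(x-a)_jA_j$. On $\Gamma$, $|\phi'G+\mu|\le C\eta\mu$. So for small $\eta$, Lemma 2.1 holds with $L_\phi$ in place of $L+\mu$.

Pass to the coordinates $(s,x)$. On $\Gamma$ this change agrees with the volume-preserving bi-Lipschitz map $(t,x)\mapsto(t+\min(|x-a|^2,1),x)$. It therefore changes $\|\cdot\|_{\pm1,\mu}$ by bounded factors. In the new coordinates let $J'=\chi(D_x/K'\mu)$. Then $\|v\|_{-1,\mu}\le\|J'v\|+\|v\|/K'$. Fixing $K'$ large, independently of $\eta$, we obtain
$$\|v\|\le C\mu^{-1}\|L_\phi v\|+C\|J'v\|.\tag{2.3}$$
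Moreover,
$$G^{-1}L_\phi=\partial_s-\phi'(s)+\sum_j\tilde A_j\partial_j,\qquad\tilde A_j=G^{-1}A_j.$$

*Step 2: frozen coefficients.* Freeze $\tilde A_j$ at a point of $\Gamma$, and write $\tilde A(\xi)=\sum\xi_j\tilde A_j$. We claim that, for small $\eta$,
$$\kappa\|V\|_{L^2(\mathbb R)}\le C\|(\partial_s-\phi'+i\tilde A(\xi))V\|_{L^2(\mathbb R)}\tag{2.4}$$
whenever $|\xi|\le2K'\mu$ and $V$ is supported in $|s|\le\eta\ell$.

For scalar $V$ and $\sigma\in\mathbb C$, integration by parts gives
$$\|(\partial_s-\phi'+i\mu\sigma)V\|^2\ge\omega^2\|V\|^2+\|(\phi'+\mu\operatorname{Im}\sigma)V\|^2,\qquad\omega^2=\phi''=\mu^2/\tau.\tag{2.5}$$

We have $\mu^{-1}\tilde A(\xi)=(I+A(z,\nu))^{-1}A(z,\zeta)$, where $\zeta=\xi/\mu$ and $|z-z^0|+|\nu|\le C\eta$. Near $(z,\nu,\zeta)=(z^0,0,\zeta_0)$, split this matrix into blocks, one for each distinct eigenvalue of $A(z^0,\zeta_0)$. Then triangularize each block by a unitary matrix. The conjugating matrices and their inverses are bounded. For small $\eta$, finitely many such neighbourhoods cover all the parameters, because $|\zeta|\le2K'$. There are three kinds of blocks.

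*(a) A block coming from a real eigenvalue.* Choosing the neighbourhood small, its diagonal entries satisfy $|\operatorname{Im}\sigma|\le1/4$. Then $|\phi'+\mu\operatorname{Im}\sigma|\ge\mu/2$. The off-diagonal entries of the operator are $O(\mu)$. So (2.5) and back-substitution give (2.4) with $\mu$ in place of $\kappa$.

*(b) A block of size at most $m$.* Here (2.5) and back-substitution give the constant $\omega(\omega/\mu)^{m-1}=\kappa$.

*(c) A block coming from a semisimple eigenvalue $\sigma(z,\zeta)$ of constant multiplicity $r$.* We show that the block is scalar, so that (2.5) gives the constant $\omega\ge\kappa$. The Riesz projector $\Pi$ and $\sigma=\operatorname{tr}(A\Pi)/r$ extend holomorphically in $\zeta$, and the identity $(A-\sigma)\Pi=0$ persists. The implicit function theorem solves $\tilde\sigma=\sigma(z,\zeta-\tilde\sigma\nu)$. The matrix
$$A(z,\zeta)-\tilde\sigma(I+A(z,\nu))=A(z,\zeta-\tilde\sigma\nu)-\tilde\sigma$$
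then has an $r$-dimensional kernel. So the block equals $\tilde\sigma I$.

This proves (2.4).

*Step 3: unfreezing.* Suppose that $v$ is also supported in a ball of radius $C\mu^{-1/2}$. Freeze the coefficients at a point of its support. The frozen operator commutes with $J'$, and $J'$ preserves supports in $s$. Let $b_j$ be $\tilde A_j$ minus its frozen value. By (2.4) and Plancherel's theorem,
$$\kappa\|J'v\|\le C\|L_\phi v\|+C\sum_j\|J'(b_j\partial_jv)\|.$$
Write $b_j\partial_jv=\partial_j(b_jv)-(\partial_jb_j)v$. Since $|b_j|\le C\mu^{-1/2}$ on the support and $\|J'\partial_j\|\le C\mu$, the sum is at most $C\mu^{1/2}\|v\|$. With (2.3) this gives
$$\kappa\|v\|\le C\|L_\phi v\|+C\mu^{1/2}\|v\|.\tag{2.6}$$

For general $v$, take a partition $\sum\chi_i^2=1$ at scale $\mu^{-1/2}$, with $\sum|\nabla\chi_i|^2\le C\mu$. Apply (2.6) to each $\chi_iv$ and sum the squares. This gives (2.6) for $v$. The last term is absorbed when $\kappa/\mu^{1/2}$ is large. ∎

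## 3. Proof of Theorem A

### 3.1. The function $h$

Let $e_1,\dots,e_N$ be the standard basis of $\mathbb R^N$. Set $a_n=\xi^0/n$, $\lambda_n=2^n$ and $\varepsilon_n=\exp(-\lambda_n^{1/m}n^{-6})$. Define
$$h(x)=\sum_{n\ge1}\varepsilon_n\,\chi\big(10n^2(x-a_n)\big)\,e^{-\lambda_n|x-a_n|^2}\sum_{k=1}^N\cos\big(k\lambda_n\xi^0\cdot(x-a_n)\big)e_k .$$
The terms have disjoint supports, none of which contains 0.

Fix $\gamma>m$, and consider derivatives of order $j\ge1$. Cauchy's inequality on polydiscs of radius $j/(\lambda_n+j)$ bounds those of the Gaussian times the cosine by $C^j(\lambda_n+j)^j$. For $1<\gamma'<\gamma$, those of the cutoff are bounded by $C^j(n^2j^{\gamma'})^j$. By Young's inequality this is at most $C^j(\lambda_n+j^\gamma)^j$, with a new $C$. Finally,
$$\varepsilon_n\le Ce^{-2\lambda_n^{1/\gamma}},\qquad\lambda^je^{-\lambda^{1/\gamma}}\le(\gamma j)^{\gamma j}.$$
So the derivatives of order $j$ of the $n$-th term are at most $C^{j+1}j^{\gamma j}e^{-\lambda_n^{1/\gamma}}$. Hence $h\in G^\gamma$, and $h$ is flat at 0.

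### 3.2. Proof of part 1

Suppose that $u,\tilde u$ are solutions with data $g+\alpha h$ and $g+\tilde\alpha h$, where $\alpha\ne\tilde\alpha$. Let $w=u-\tilde u$. Define $L$ using $z=(t,x,u,\nabla_xu)$; in the quasilinear case replace the last entry by $p^0$. To make $z$ globally Lipschitz, compose it with the nearest-point projection onto a small cylinder $[0,T']\times\overline B(0,r')$.

In the quasilinear case put $W=w$. In the general case put $W=(w,\partial_1w,\dots,\partial_dw)$, and let $L$ act on each vector component. Subtract the two equations, and in the general case also their first spatial derivatives. We find that $W$ is Lipschitz and that
$$|LW|\le C|W|\quad\text{a.e. near the origin, for }t>0.\tag{3.1}$$

*Parameters.* Let $n$ be large, and write $a=a_n$, $\lambda=\lambda_n$. By (NH) and the reality of $A$, the matrix $A(z(0,a),\xi^0)$ has an eigenvalue $\sigma$ with $\operatorname{Im}\sigma\ge2c_0$. Here $c_0\in(0,1/2]$ does not depend on $n$. Take
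$$\mu=c_0\lambda,\qquad\tau=\mu^{1/m}n^{-5},\qquad\text{so that}\qquad\ell\le n^{-5},\quad\kappa=\mu^{1/2}n^{5m/2}.$$
Let $b=\varepsilon_n$ in the quasilinear case and $b=\lambda\varepsilon_n$ in the general case. On the ball $|x-a|^2\le2n^{-5}$, only the $n$-th term of $h$ is present, and its cutoff equals 1. On this ball,
$$|W(0,x)|+\mu^{-1}|\nabla_xW(0,x)|\le Cb\,e^{-\lambda|x-a|^2}.\tag{3.2}$$

*An upper bound.* Extend $W$ to $t<0$ by $(1+\mu t)_+W(0,x)$. Let $v=\rho(s)W$, where $\rho=1$ for $s\le\eta\ell/2$, $\rho=0$ for $s\ge\eta\ell$, and $|\rho'|\le C/\ell$. Then $v$ is Lipschitz. Its support lies in $\Gamma\cap\{|x-a|^2\le2n^{-5}\}$. On this support $\phi\le2$, and $-\mu s\le\phi\le-\mu s/2$ when $s\ge0$. By (3.2) and (3.1),
$$\|e^\phi Lv\|_{L^2(t<0)}\le Cb\mu^{1/2-d/4},\qquad\|e^\phi Lv\|_{L^2(t>0)}\le C\|e^\phi v\|+C\mu e^{-\eta\tau/4}.$$
By the choice of $\tau$ and $\varepsilon_n$, we have $e^{-\eta\tau/4}=O(\varepsilon_n\mu^{-j})$ for every $j$. Since $\mu^{1/2}/\kappa\to0$, Proposition 2.2 gives
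$$\|e^\phi v\|+\|e^\phi Lv\|_{L^2(t>0)}=o(b\mu^{-d/4})\qquad(n\to\infty).\tag{3.3}$$

*Testing against an unstable wave packet.* Let $l$ be a unit row vector with $lA(z(0,a),\xi^0)=\sigma l$. Choose $k\le N$ with $|l_k|\ge N^{-1/2}$, and set
$$\psi=e^{-\lambda|x-a|^2}e^{ik\lambda(\sigma t-\xi^0\cdot(x-a))}\,l,\qquad\Psi=\partial_t\psi+\sum_j\partial_j(\psi A_j).$$
The $A_j$ are Lipschitz, so for $t\ge0$,
$$|\psi|\le e^{-2\mu s},\qquad|\Psi|\le C(1+\mu t+\mu|x-a|)e^{-2\mu s}.$$
Hence $e^{\mu s}\psi$ and $e^{\mu s}\Psi$ have norm $O(\mu^{-d/4})$ in $L^2(t>0)$.

Let $v'=\rho w$ in the quasilinear case and $v'=\rho\,\xi^0\cdot\nabla w$ in the general case. Integration by parts and (3.3) give
$$\int_{t=0}\psi v'\,dx=-\iint_{t>0}(\psi Lv'+\Psi v')\,dt\,dx=o(b\mu^{-d/2}).$$

The left side can be computed from the formula for $h$. Substitute $x=a+\lambda^{-1/2}X$, note that $\lambda\ell\to\infty$, and apply the Riemann–Lebesgue lemma. Only the $k$-th cosine contributes to leading order, and
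$$\Big|\int_{t=0}\psi v'\,dx\Big|\ge|\alpha-\tilde\alpha|\,b\lambda^{-d/2}\Big(\tfrac12(\pi/2)^{d/2}N^{-1/2}-o(1)\Big).$$
This is a contradiction. ∎

### 3.3. Proof of part 2

Conditions (NH) and (S) persist at base points near $z^0$, with the same $\xi^0$ and $m$. Let $\mathcal U\subset X$ be the corresponding open set of data.

Let $\mathcal F_j$ be the set of $g\in X$ that have a solution on $[0,1/j]\times\overline B(0,1/j)$ with $\|(u,\nabla_xu)\|_{W^{1,\infty}}\le j$. In the quasilinear case require $\|u\|_{W^{1,\infty}}\le j$ instead. The set $\mathcal F_j$ is closed, by the Arzelà–Ascoli theorem and, in the quasilinear case, weak-$*$ convergence of the derivatives.

By part 1, each line in direction $h$ meets $\mathcal F_j\cap\mathcal U$ at most once. So $\mathcal F_j\cap\mathcal U$ has empty interior. Every solvable datum lies in some $\mathcal F_j$. ∎

## 4. Proof of Theorem B

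The notation of this section is independent of the previous ones. Write $x=x_1$, $y=x_2$ and $P=\partial_t^2-\partial_x\partial_y$. Any further space variables are parameters; they are treated like $y$ in all estimates, and we suppress them. Let $\Omega=[0,1]\times[-1,1]^d$, and let $\|\cdot\|_j$ be the norm of $C^j(\Omega)$. Fix a smooth $\vartheta:\mathbb R\to[0,1]$ equal to 0 on $(-\infty,1]$ and to 1 on $[2,\infty)$.

The idea is that waves travelling almost parallel to $\{t=0\}$ can enter $\Omega$ from the side without changing the Cauchy data. Their cubic interaction can cancel any small error in the equation.

### 4.1. The correction step

**Lemma 4.1.** *Given $K\in\mathbb N$ and constants $(c_j)_{j\ge0}$, there are constants $C$ and $(D_j)_{j\ge0}$ with the following property. Let $\mu\ge2$ be an integer and let $0<\delta\le\mu^{-42}$. Let $u,R\in C^\infty(\Omega)$ satisfy*
$$\|u\|_j\le c_j\mu^j,\qquad\|R\|_j\le c_j\delta\mu^j\quad(j\ge0),\qquad R=0\ \text{ for }t\le\mu^{-1/2}.$$
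*Then there is $w\in C^\infty(\Omega)$, vanishing for $t\le\mu^{-1/2}/4$, such that*
$$\|w\|_j\le D_j\delta^{1/3}\mu^{14+138j}\quad(j\ge0),\qquad\|R+Pw-(u+w)^3+u^3\|_0\le C\mu^{-K}.$$
*If $\mu\ge C$, then also $|w|\ge\delta^{1/3}$ at some point with $t\le2\mu^{-1/2}$ and $|(x,y)|\le\mu^{-1}$.*

*Proof.* All constants below may depend on $K$ and $(c_j)$. They do not depend on $\mu,\delta,u,R$.

**Profiles.** Put
$$M=\mu^6,\qquad\Lambda=M^{10},\qquad\beta(t)=\frac{(\delta M^4)^{1/3}}{1+e^{\sqrt\mu-\mu t}}.$$
Then $M\beta\le1$. A *profile* is a finite sum $W=\sum_{k\in\mathbb Z^2}W_k(t,x,y)e^{ik\cdot\theta}$ with smooth coefficients. Its mean is $\langle W\rangle=W_0$.

For a positive function $b(t)$, write $W=O(b)$ if all modes of $W$ satisfy $|k_1|\le CM^2$ and $|k_2|\le CM^3$, and if for all $\alpha,j,t$,
$$\sum_k\sup_{x,y}|\partial_{t,y}^\alpha\partial_x^jW_k(t,x,y)|\le C_{\alpha,j}\,b(t)\,\mu^{|\alpha|}M^{4j}.$$
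Then $O(b)O(b')=O(bb')$, and $\beta^p=O(\beta^p)$ for each integer $p$. Also $u=O(1)$. The denominator of $\beta$ is at most 2 on the support of $R$, so $R=O(M^{-4}\beta^3)$.

We shall substitute $\theta=(\Lambda t,\Lambda^2y)$. Under this substitution $P$ corresponds to $\mathcal P=\Lambda^2P_0+P_1$, where
$$P_0=\partial_{\theta_1}^2-\partial_x\partial_{\theta_2},\qquad P_1=2\Lambda\partial_t\partial_{\theta_1}+P.$$
Our aim is to make the following error small:
$$\mathcal E(W)=R+\mathcal PW-(u+W)^3+u^3 .$$

**The leading waves.** Let $I=\{n\in\mathbb Z:1\le|n|\le M\}$. Set
$$(p_n,q_n)=(n,n)\ \text{ for }n>0,\qquad(p_n,q_n)=\big((M+1)n,(M+1)^2n\big)\ \text{ for }n<0.$$
Then $p_n^2=nq_n$. The numbers $|p_n|$ are distinct and nonzero, and so are the numbers $|q_n|$. Consequently the set
$$\Sigma=\{(\pm p_n,q_n),\ (0,-2q_n):n\in I\}$$
satisfies $0\notin\Sigma$ and $0\notin\Sigma+\Sigma$. Define
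$$B=\beta\sum_{n\in I}\sin(p_n\theta_1)\,e^{i(q_n\theta_2+nx)}.$$
Then $P_0B=0$ and $\langle B\rangle=\langle B^2\rangle=0$. Also $\langle B^3\rangle=0$, because $B$ is odd in $\theta_1$. Finally,
$$\frac1{2\pi}\int_0^{2\pi}B^2\,d\theta_1=\frac{\beta^2}2\sum_{n\in I}e^{2i(q_n\theta_2+nx)}.\tag{4.1}$$

**Graded classes.** For $a>0$, write $W\in\mathcal C(a)$ if $W=W^{(1)}+W^{(2)}+W^{(3)}$, where $W^{(i)}=O(a\beta^i)$, all modes of $W^{(1)}$ lie in $\Sigma$, and $\langle W^{(2)}\rangle=0$. For example, $B\in\mathcal C(M)$. These classes have four properties.

(i) $\mathcal C(a)\mathcal C(a')\subset\mathcal C(aa')$, because $0\notin\Sigma+\Sigma$ and $\beta\le1$. Also $u\,\mathcal C(a)\subset\mathcal C(a)$.

(ii) If $W\in\mathcal C(a)$, then $W=O(a\beta)$ and $\langle W\rangle=O(a\beta^3)$. In particular $\langle W\rangle\in\mathcal C(a)$.

(iii) $P_1$ acts mode by mode and maps $\mathcal C(a)$ into $\mathcal C(M^{13}a)$.

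(iv) If $G\in\mathcal C(a)$ has mean zero, then $P_0V=G$ has a solution $V\in\mathcal C(a)$ of mean zero.

To prove (iv), take $V_k=-G_k/k_1^2$ when $k_2=0$, and otherwise
$$V_k=\frac i{k_2}\int_0^xe^{i(x-x')k_1^2/k_2}G_k(t,x',y)\,dx'.$$
The estimates follow because $k_1^2/k_2$ is real and bounded by $CM^4$.

We say that $W$ has *type* $(a^*,a)$ if
$$W-B\in\mathcal C(M^{-3}),\qquad\mathcal E(W)-\langle\mathcal E(W)\rangle\in\mathcal C(a^*),\qquad\langle\mathcal E(W)\rangle\in\mathcal C(a).$$
We have $\mathcal E(B)=R+P_1B-3u^2B-3uB^2-B^3$, whose mean is $R$. So $B$ has type $(M^{14},M^{-4})$. We improve the type by two operations.

**First operation.** *If $W$ has type $(a^*,a)$ with $a^*\le M^{14}$, there is a profile of type $(M^{-7}a^*,\ a+M^{-18}a^*)$.*

Use (iv) to solve $\Lambda^2P_0V=\langle\mathcal E(W)\rangle-\mathcal E(W)$, with $V\in\mathcal C(M^{-20}a^*)\subset\mathcal C(M^{-3})$. Then
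$$\mathcal E(W+V)=\langle\mathcal E(W)\rangle+P_1V-\big[(u+W+V)^3-(u+W)^3\big].$$
Here $P_1V\in\mathcal C(M^{-7}a^*)$ has mean zero. The bracket lies in $\mathcal C(M^{-18}a^*)$, by (i) and $W\in\mathcal C(M)$. So $W+V$ has the stated type.

**Second operation.** *If $W$ has type $(a,a)$ with $a\le M^{-4}$, there is a profile of type $(M^3a,\ a/\mu)$.*

Let $e=\langle\mathcal E(W)\rangle=O(a\beta^3)$. Extend $e$ from $x\in[-1,1]$ to a $\pi$-periodic function of $x$ with zero average, by making it constant in $x$ on $(1,\pi-1)$. The extension may be discontinuous. Let $\sum_{n\ne0}\gamma_n(t,y)e^{2inx}$ be its Fourier series. By Parseval's identity,
$$\Big(\sum_n|\partial^\alpha_{t,y}\gamma_n|^2\Big)^{1/2}\le C_\alpha a\beta^3\mu^{|\alpha|}.$$
On $\Omega$ we have
$$e=\sum_{n\in I}\gamma_ne^{2inx}+\partial_xH,\qquad H=\sum_{|n|>M}\frac{\gamma_ne^{2inx}}{2in}.\tag{4.2}$$
The function $H$ is smooth on $\Omega$, and $H=O(M^{-1/2}a\beta^3)=O(\mu^{-3}a\beta^3)$. When no $x$-derivative is taken, this follows from the Cauchy–Schwarz inequality. For $j\ge1$ derivatives in $x$, the first identity in (4.2) gives the bound $Ca\beta^3\mu^{|\alpha|}(M^{4j-4}+M^j)$, which suffices.

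Define
$$V=\int_0^yH(t,x,y')\,dy',\qquad Z=\frac2{3\beta^2}\sum_{n\in I}\gamma_n(t,y)\,e^{-2iq_n\theta_2}.$$
Then $V=O(\mu^{-3}a\beta^3)$ and $Z\in\mathcal C(Ma)$, so both lie in $\mathcal C(M^{-3})$. Since $Z$ does not depend on $x$ or $\theta_1$,
$$\mathcal PZ=\partial_t^2Z,\qquad\mathcal PV=-\partial_xH+O(\mu^{-1}a\beta^3).$$
The modes of $Z$ lie in $\Sigma$, so $\langle Z\rangle=\langle BZ\rangle=0$. By (4.1),
$$\langle3(u+B)^2Z\rangle=\langle3B^2Z\rangle=\sum_{n\in I}\gamma_ne^{2inx}.\tag{4.3}$$

Put $W'=W-B\in\mathcal C(M^{-3})$. Then
$$(u+W+Z)^3-(u+W)^3-3(u+B)^2Z=3(2u+2B+W')W'Z+3(u+W)Z^2+Z^3.$$
The right side lies in $\mathcal C(a/M)$, by (i) and $a\le M^{-4}$. Adding $V$ changes the cube by $O(\mu^{-3}a\beta^3)$, because $u,W,Z,V$ are all $O(1)$. Therefore, modulo $\mathcal C(a/\mu)$,
$$\mathcal E(W+Z+V)\equiv\mathcal E(W)-\partial_xH-3(u+B)^2Z+\partial_t^2Z .$$
By (4.2) and (4.3), the right side has mean zero. It lies in $\mathcal C(M^3a)$. So $W+Z+V$ has the stated type.

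**Conclusion.** Apply the first operation three times to $B$. This gives a profile of type $(M^{-4},M^{-4})$. For $a\le M^{-4}$, the second operation followed by the first turns type $(a,a)$ into type $(a/\mu,a/\mu)$. After $K$ such rounds we have a profile with
$$W-B=O(M^{-3}\beta),\qquad W=O(M\beta),\qquad|\mathcal E(W)|\le C\mu^{-K}.$$
Set
$$w=\vartheta(4\sqrt\mu\,t)\,W(t,x,y,\Lambda t,\Lambda^2y).$$
We have $M\beta\le\delta^{1/3}\mu^{14}$, and each derivative costs at most $C\Lambda^2M^3=C\mu^{138}$. This proves the bounds on $w$.

For $t\ge\mu^{-1/2}/2$, the error $R+Pw-(u+w)^3+u^3$ equals $\mathcal E(W)$ evaluated at $\theta=(\Lambda t,\Lambda^2y)$. For smaller $t$ we have $R=0$ and $\beta\le e^{-\sqrt\mu/2}$. There the error is at most $C\mu^{282}e^{-\sqrt\mu/2}\le C\mu^{-K}$.

Finally, choose $t\in[\mu^{-1/2},2\mu^{-1/2}]$ with $\sin\Lambda t=1$, and take $x=0$. The coefficient of $e^{i\theta_2}$ in $B$ is then $\beta(t)$. So $|B|\ge\beta(t)$ for some $y\in[0,2\pi\Lambda^{-2}]$. At that point $|w|\ge\beta(t)/2\ge\delta^{1/3}$, if $\mu$ is large. ∎

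### 4.2. The iteration

We use smoothing operators $S_\mu$ on $\Omega$ that satisfy, for all $j\ge0$,
$$\|S_\mu v\|_j\le C_j\mu^j\|v\|_0,\qquad\|v-S_\mu v\|_0\le C_j\mu^{-j}\|v\|_j.$$
They are obtained from Seeley's extension operator, followed by convolution with a Schwartz kernel whose Fourier transform equals 1 near the origin.

**The starting point.** Equation (1.2) determines a formal Taylor series in $t$. By Borel's lemma there is $u_0\in C^\infty(\Omega)$, with the given Cauchy data, such that $r=Pu_0-u_0^3-f$ is flat at $t=0$. For $0<T\le1$ put
$$\mathcal N(u)=Pu-u^3-f-\vartheta(t/T)\,r .$$
A solution of $\mathcal N(u)=0$ solves the original equation for $t\le T$. The functions $\vartheta(t/T)r$ are bounded in $C^\infty(\Omega)$, uniformly in $T$. Moreover $|\mathcal N(u_0)|\le C_jt^j$ for all $j$, uniformly in $T$, and $\|\mathcal N(u_0)\|_0\to0$ as $T\to0$.

**Parameters.** For each integer $K\ge100$, the argument below produces constants $C_K$ and $D_{K,j}$. They depend only on $K,j,u_0,f$, and we take them nondecreasing in $K$. Choose integers
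$$\nu_*(K)\ge\max(2,C_K,D_{K,0},\dots,D_{K,K}).$$
Let $\nu_0=\nu_*(100)$ and $\nu_{q+1}=\nu_q^{300}$. Choose integers $K_q\to\infty$ with $K_0=100$ and $K_{q+1}\in\{K_q,K_q+1\}$, increasing so slowly that $\nu_q\ge\nu_*(K_q)$. Finally, choose $T$ so that $\|\mathcal N(u_0)\|_0\le\nu_0^{-100}$.

**Induction.** We construct $u_{q+1}=u_q+w_q$ so that $w_q$ vanishes for $t\le1/(4\nu_q)$ and
$$\|\mathcal N(u_q)\|_0\le\nu_q^{-K_q},\qquad\|w_q\|_j\le D_{K_q,j}\,\nu_q^{28-K_q/3+276j}\quad(j\ge0).\tag{4.4}$$
The second bound implies $\|w_q\|_0\le\nu_q^{29-K_q/3}\le\nu_q^{-1}$.

Suppose that $u_q$ has been constructed. Write $\nu=\nu_q$, $K=K_q$, $\mu=\nu^2$, $\delta=\nu^{-K}$ and $J=400K$. The properties of the earlier $w_p$ give
$$\|u_q\|_0\le\|u_0\|_0+1,\qquad\|u_q\|_j\le C_{K,j}\nu^j,\qquad u_q=u_0\ \text{ for }t\le2/\nu .$$
In particular $\|\mathcal N(u_q)\|_J\le C'_K\nu^{J+2}$. Put
$$\tilde u=S_\mu u_q,\qquad R=\vartheta(\nu t)\,S_\mu\mathcal N(u_q).$$
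The smoothing estimates, and the bound $|\mathcal N(u_0)|\le C_Jt^J$ for $t\le2/\nu$, give
$$\|u_q-\tilde u\|_0+\|\mathcal N(u_q)-R\|_0\le C''_K\nu^{2-J}.\tag{4.5}$$

The pair $(\tilde u,R)$ satisfies the hypotheses of Lemma 4.1, with constants $c_j$ that depend only on $\|u_0\|_0$. Apply the lemma with $200K$ in place of its exponent $K$. It gives $w_q$ satisfying the second bound in (4.4), and this defines $D_{K,j}$. Since
$$\mathcal N(u_q+w_q)=\mathcal N(u_q)+Pw_q-(u_q+w_q)^3+u_q^3,$$
the lemma and (4.5) yield
$$\|\mathcal N(u_{q+1})\|_0\le C_K\nu^{2-400K}\le\nu^{3-400K}\le\nu_{q+1}^{-(K+1)}.$$
This defines $C_K$, which we also take at least as large as the constant $C$ of the lemma. The induction is complete.

**Convergence.** Fix $j$. Once $K_q\ge j$, we have $\|w_q\|_j\le\nu_q^{29-K_q/3+276j}$. This is summable, because $K_q\to\infty$. So $u_q$ converges in $C^\infty(\Omega)$ to a function $u$ with $\mathcal N(u)=0$. Each $w_q$ vanishes near $t=0$, so $u-u_0$ is flat there. This proves existence.

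**Zero data.** If $g_0=g_1=0$ and $f=0$, take $u_0=0$. At the point given by Lemma 4.1 at stage $q$, we have $u_q=0$ and $|w_q|\ge\nu_q^{-K_q/3}$. On the other hand,
$$\sum_{p>q}\|w_p\|_0\le2\nu_{q+1}^{29-K_q/3}\le2\nu_q^{-13K_q}.$$
So $u\ne0$ at that point. These points tend to the origin, which completes the proof of Theorem B. ∎

### 4.3. Data of finite regularity

For the last assertion of Corollary C we need the following variant. *For every $k\ge2$ there is $k'$ such that (1.2) has a local $C^k$ solution whenever $g_0,g_1,f\in C^{k'}$.*

Run the iteration with the constant value $K_q=K=100+828k$, with $\nu_0=\nu_*(K)$, and with $T$ so small that $\|\mathcal N(u_0)\|_0\le\nu_0^{-K}$. Let $J=400K$. Lemma 4.1 is applied only to smoothed functions. So the argument needs only that $u_0,f\in C^{J+2}$ and that all derivatives of $r$ of order at most $J$ vanish at $t=0$.

For $k'$ large, a truncation of the formal Taylor series provides such a $u_0$. By (4.4), $\|w_q\|_k\le\nu_q^{-1}$. Hence $u_q$ converges in $C^k$ to a solution. ∎
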